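# Chow rings and cobordism of extraspecial groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Totaro's conjecture for all extraspecial $p$-groups, at every prime: the cobordism of the classifying space is concentrated in even degrees and determines the Chow ring. We also show that these classifying spaces are mixed Tate, so that the corresponding fields of invariants have trivial unramified cohomology.

**Contents.** 1. Introduction. 2. Preliminaries on cycle modules. 3. Heisenberg groups. 4. The Chow ring and cobordism. 5. A word on Chevalley groups.

## 1. Introduction

**1.1.** Let $G$ be a finite group. Totaro [T2] defined the Chow ring of $BG$ by means of smooth complex varieties approximating it, and refined the cycle map to a homomorphism
$$cl^0: CH^*(BG)\longrightarrow MU^*(BG)\,\hat\otimes_{MU^*}\mathbb Z .$$
He conjectured that $cl^0$ is an isomorphism at a prime $p$ whenever $MU^*(BG)$ is concentrated in even degrees at $p$. He proved this for abelian and symmetric groups, and Guillot [G1] treated $GL_n(\mathbb F_q)$ modulo odd primes not dividing $q$. In these examples the Chow ring can be read off from subgroups which are already understood.

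Extraspecial groups are the standard case where this stops working. The group $2^{1+4}_+$ is the source of Totaro's Chow classes which vanish in cohomology [T1]. The Chow ring of $2^{1+6}_+$ is not generated by transferred Euler classes [G3]. For odd $p$, even the mod $p$ cohomology of $p^{1+2n}$ is unknown in general.

The positive results in the literature concern small orders. Cobordism and Morava K-theory were computed for $p^{1+2}$ in [TY] and for $2^{1+4}$ in [SY]. The Chow ring is independent of field extensions for groups of order at most $p^4$ or of order $32$ [T3, T4], and groups of order $p^3$ are mixed Tate [P].

**1.2.** In this paper we treat all extraspecial groups at once.

**Theorem.** *Let $G$ be a finite group whose Sylow $p$-subgroups have a commutator subgroup of order at most $p$; for example, an extraspecial $p$-group of any order. After localising at $p$, the following hold.*

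1. *$BG$ is approximated by varieties whose motives are mixed Tate, and $CH^*(BG)\otimes CH^*(Y)\cong CH^*(BG\times Y)$ for every smooth variety $Y$.*
2. *The cobordism and the Morava K-theories of $BG$ are concentrated in even degrees.*
3. *The map $cl^0$ is an isomorphism.*

*If $G$ is a $p$-group and $W$ is a faithful representation, then the smooth projective models of $W/G$ have universally trivial $CH_0$. In particular $\mathbb C(W)^G$ has trivial unramified cohomology in all degrees.*

The geometric part of the proof is in section 3, and the comparison with cobordism in section 4. Section 5 extends the theorem to other central products, and to some Chevalley groups at a torsion prime.

Some hypothesis on $G$ is needed: (1) fails for certain groups of order $p^5$ [T4], and (2) fails for Kriz's group [K]. We do not settle Totaro's conjecture for all finite groups, and we do not give generators and relations for the rings above.

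**1.3.** The strategy is to avoid computing anything. Whatever is not Tate in $BG$ is detected by Chow groups with coefficients in a cycle module which vanishes on $\mathbb C$. For $p^{1+2n}$, an induction confines these groups to degrees less than $p^n$.

The group $Sp_{2n}(\mathbb Z)$ acts on a torus bundle over the relevant quotient, and a homotopy built from the Steinberg relation shows that it acts trivially on the groups in question. But $Sp_{2n}(\mathbb F_p)$ contains an element of order $p^n+1$, and this forces any non-zero class to propagate through $p^n+1$ consecutive degrees. There is no room for that.

The link between mixed Tate motives, Künneth formulae and decompositions of the diagonal is taken from Totaro [T4]. The filtration used in 2.3 appears in [EKLV], and the substitution used in 3.4 is a quantum cluster mutation [FG]. Passing from Morava K-theory to cobordism follows the philosophy of [RWY] and [G1].

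**1.4.** *Notations & Conventions.* The prime $p$ is arbitrary, and $\zeta=e^{2\pi i/p}$. Varieties are quasi-projective over $\mathbb C$. A *stack* is a quotient $[Y/G]$ of a smooth variety by a linear algebraic group. We write $\Omega^*$ for algebraic cobordism [LM] and $L=MU^*$ for the Lazard ring. Completed tensor products are as in [T2] and [G1].

## 2. Preliminaries on cycle modules

**2.1.** *Chow groups with coefficients.* A cycle module $M$, in the sense of Rost [Ro], assigns to each finitely generated field $F/\mathbb C$ a graded module $M(F)$ over the Milnor K-theory of $F$, with transfer and residue maps. Ours will always be $\mathbb Z_{(p)}$-linear.

For a smooth variety $X$, Rost defines groups $A^i(X;M)$, which vanish for $i>\dim X$. They are the Zariski cohomology groups of the sheaf $\mathcal M$ of unramified elements. They are contravariant and homotopy invariant. They have Gysin sequences, transfers for finite coverings, a projective bundle formula, and long exact sequences in $M$. If $t$ is the coordinate on $\mathbb G_m$, then
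$$A^*(\mathbb G_m\times X;M)=A^*(X;M)\oplus\{t\}\cdot A^*(X;M).\tag{$*$}$$

For a stack one puts $A^i([Y/G];M)=A^i((Y\times U)/G;M)$. Here $U$ is an invariant open subset of a representation, on which $G$ acts freely, and whose complement has codimension greater than $i+1$. This depends only on the stack and has the same formal properties (cf. [G2]).

**2.2.** *Acyclic stacks.* Call $M$ *null* if $M(\mathbb C)=0$. Call a stack $\mathcal X$ *acyclic* if $A^*(\mathcal X;M)=0$ for every null $M$. A point is acyclic.

**Lemma.**

(a) *Let $\mathcal X'\subset\mathcal X$ be a smooth closed substack. If two of $\mathcal X'$, $\mathcal X$ and $\mathcal X\setminus\mathcal X'$ are acyclic, so is the third.*

(b) *Let $\mathcal E$ be a vector bundle of positive rank on $\mathcal X$. If one of $\mathcal X$, $\mathcal E$, $\mathcal E\setminus 0$ and $\mathbb P(\mathcal E)$ is acyclic, they all are.*

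(c) *If $\mathcal X$ is acyclic, so is every torsor over $\mathcal X$ under a torus, and so is $\mathcal X\times BD$ for every diagonalisable group $D$.*

(d) *If $H\subset G$ has finite index prime to $p$ and $BH$ is acyclic, so is $BG$.*

*Proof.* Part (a) is the Gysin sequence, and (d) is the transfer. In (b), the only point to check is that $\mathcal X$ is acyclic when $\mathcal E\setminus 0$ is. In that case the Gysin map $A^{i-r}(\mathcal X;M)\to A^i(\mathcal X;M)$ is bijective, where $r$ is the rank, and we conclude by induction on $i$.

A torsor under a torus is an iterated complement of zero sections in line bundles. Finally, $B\mathbb G_m$ is approximated by projective spaces, and $B\mu_e$ is a $\mathbb G_m$-torsor over it. This gives (c). ∎

**2.3.** *A vanishing criterion.* Let $T=\mathrm{Hom}(\Lambda,\mathbb C^*)$ be a torus, and let $\pi:Z\to Y$ be a $T$-torsor of smooth varieties. Let $\phi$ be an automorphism of $Z$ covering an automorphism of $Y$. We suppose that
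$$\phi(t\cdot z)=(t\circ\gamma)\cdot\phi(z)$$
for some $\gamma\in GL(\Lambda)$.

**Proposition.** *Let $M$ be a cycle module killed by $p$, and let $d\ge 1$. Assume that*

- *$\gamma$ has an eigenvalue $\epsilon$ on $\Lambda\otimes\overline{\mathbb F}_p$ whose multiplicative order exceeds $d$;*
- *$\phi$ acts trivially on $A^i(Z;M)$ for $i<d$;*
- *$A^d(Y;M)=0$.*

*Then $A^i(Y;M)=0$ for all $i\le d$.*

*Proof.* We may replace $M$ by $M\otimes\overline{\mathbb F}_p$. Put $\Lambda'=\Lambda\otimes\overline{\mathbb F}_p$.

The torsor is Zariski locally trivial. A local trivialisation attaches to each $u\in\Lambda$ a unit $t^u$ on $Z$, and changing it multiplies $t^u$ by a unit coming from $Y$. Symbols act on $M$ in an alternating way, because $-1$ is a $p$-th power. By $(*)$, the sheaf $\mathcal M_Z$ has no higher direct images, and $\mathcal P=\pi_*\mathcal M_Z$ is locally isomorphic to $\bigwedge^*\Lambda'\otimes\mathcal M_Y$ through
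$$u_1\wedge\dots\wedge u_s\otimes m\longmapsto\{t^{u_1},\dots,t^{u_s}\}\cdot m .$$
In particular $H^i(Y,\mathcal P)=A^i(Z;M)$.

Choose a non-zero linear form $\nu$ on $\Lambda'$ with $\nu\circ\gamma=\epsilon\nu$. Contraction with $\nu$ is the operator
$$\iota\big(\{t^{u_1},\dots,t^{u_s}\}\cdot m\big)=\sum_j(-1)^{j-1}\nu(u_j)\,\{t^{u_1},\dots,\widehat{t^{u_j}},\dots,t^{u_s}\}\cdot m .$$
The same formula holds after multiplying each $t^u$ by a unit from $Y$, so $\iota$ is globally defined on $\mathcal P$. Its kernel $\mathcal Q$ is equal to its image. We obtain an exact sequence
$$H^{i-1}(\mathcal Q)\xrightarrow{\ \delta\ }H^i(\mathcal Q)\longrightarrow A^i(Z;M)\xrightarrow{\ \iota\ }H^i(\mathcal Q)\xrightarrow{\ \delta\ }H^{i+1}(\mathcal Q).$$
Now $\phi^*t^u$ is $t^{\gamma u}$ times a unit from $Y$. Hence $\iota\phi^*=\epsilon\,\phi^*\iota$. It follows that $\phi^*$ preserves $\mathcal Q$, and that $\phi^*\delta=\epsilon\,\delta\phi^*$.

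The filtration by the length $s$ of symbols is also globally defined. On $\mathcal Q$ it has quotients $\bigwedge^s(\ker\nu)\otimes\mathcal M_Y$, and its first step is $\mathcal M_Y$. Therefore $H^d(\mathcal Q)=0$.

Suppose that $A^i(Y;M)\neq0$ for some $i<d$, and take $i$ minimal. The filtration shows that $H^{i-1}(\mathcal Q)=0$ and that $A^i(Y;M)$ injects into $H^i(\mathcal Q)$. Pick $0\ne\xi\in H^i(\mathcal Q)$. As $H^i(\mathcal Q)$ injects into $A^i(Z;M)$, we have $\phi^*\xi=\xi$.

Since $H^d(\mathcal Q)=0$, there is an $r$ with $0\le r<d-i$ such that $\eta=\delta^r\xi$ is non-zero and $\delta\eta=0$. On the one hand, $\phi^*\eta=\epsilon^r\eta$. On the other hand, $\eta$ is the image under $\iota$ of an element of $A^{i+r}(Z;M)$, which is fixed by $\phi^*$. So $\phi^*\eta=\epsilon^{-1}\eta$. Thus $\epsilon^{r+1}=1$ with $1\le r+1\le d$, a contradiction. ∎

## 3. Heisenberg groups

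**3.1.** Let $\mathcal A$ be the algebra generated by invertible elements $X_1,Y_1,\dots,X_n,Y_n$, which commute except that $X_iY_i=\zeta Y_iX_i$. It has a basis of monomials $X^u$ indexed by the symplectic lattice $\Lambda=\mathbb Z^{2n}$. We write $e\in\Lambda$ for the exponent of $X_1$.

This is an Azumaya algebra of degree $p^n$ over its centre, which is the Laurent polynomial ring on the $X_i^p$ and the $Y_i^p$. Let $\rho_0:\mathcal A\to\mathrm{End}(W)$ be the irreducible representation in which all the $X_i^p$ and $Y_i^p$ act as $1$. Thus $\dim W=p^n$.

The *Heisenberg group* $H_n\subset GL(W)$ is generated by the scalars and the $\rho_0(X^u)$. Put
$$V=H_n/\mathbb G_m\cong(\mathbb Z/p)^{2n},\qquad T=\mathrm{Hom}(\Lambda,\mathbb C^*).$$
We identify $V$ with the $p$-torsion of $T$ by the rule $v\rho_0(X^u)v^{-1}=v(u)\rho_0(X^u)$. The group $V$ is its own centraliser in $PGL(W)$, so its normaliser is finite.

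Our aim is to show that $BH_n$ is acyclic. By (2.2, lemma), it is the same to show this for
$$\mathcal Y_n=[(W\setminus0)/H_n]=[\mathbb P(W)/V].$$

**3.2.** *Stabilisers.* Let $F_n$ be the quotient by $V$ of the open subset of $\mathbb P(W)$ where $V$ acts freely. It is a variety of dimension $p^n-1$.

**Lemma.** *The complement of $F_n$ in $\mathcal Y_n$ is stratified by stacks of the form $F_{n-r}\times B(\mathbb Z/p)^r$ with $r\geq1$.*

*Proof.* The stabiliser $U\subset V$ of a line is isotropic for the commutator form. Let $r$ be its rank. The preimage of $U$ in $H_n$ is abelian and has $p^r$ eigenspaces in $W$, each of dimension $p^{n-r}$.

The group $V$ permutes these eigenspaces transitively, with stabiliser $U^\perp\cong U\times U^\perp/U$. On the projective space of each eigenspace, $U$ acts trivially and $U^\perp/U$ acts as in 3.1 with $n-r$ in place of $n$. So the points with stabiliser exactly $U$ contribute $F_{n-r}\times BU$. ∎

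**3.3.** *A variety of modules.* Let $R$ be the variety of algebra homomorphisms $\rho:\mathcal A\to\mathrm{End}(W)$. Each $\rho$ is determined up to conjugacy by its central character. So $R$ is a $PGL(W)$-torsor over the spectrum of the centre. Every $\rho$ is conjugate to a twist $X^u\mapsto t(u)\rho_0(X^u)$ with $t\in T$. It follows that
$$Z=(R\times\mathbb P(W))/PGL(W)=(T\times\mathbb P(W))/V,$$
where $V$ acts diagonally. This smooth variety is a $T$-torsor over $\mathcal Y_n$. The scalar $\rho(X_1)^p=t(e)^p$ defines an invertible function $a$ on $Z$.

Let $\Phi$ be the group of automorphisms $\phi$ of $\mathcal A$ such that $\phi(X^u)\in\mathbb C^*X^{\gamma u}$ for some $\gamma\in Sp(\Lambda)$. It is an extension of $Sp(\Lambda)$ by $T$. It acts on $R$ by composition, and hence on $Z$.

Every $\gamma$ has a lift $\phi$ which fixes the central character of $\rho_0$. For such a lift, $\rho_0\circ\phi=w\rho_0w^{-1}$ with $w\in PGL(W)$ normalising $V$. One has $w^{-1}vw=v\circ\gamma$ for $v\in V$, and $\phi$ acts on $Z$ by
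$$(t,y)\longmapsto(t\circ\gamma,\ w^{-1}y).\tag{$**$}$$

**3.4.** *The Steinberg homotopy.* The next result is the heart of the matter.

**Proposition.** *Suppose that $n\geq 1$ and that $BH_{n-1}$ is acyclic. If $M$ is null and killed by $p$, then $\Phi$ acts trivially on $A^*(Z;M)$.*

*Proof.* We omit $M$ from the notation. Any action of $\mathbb G_m$ on $Z$ is trivial on $A^*(Z)$. This follows from $(*)$, because $\mathbb C^*$ is divisible and so the symbols $\{\lambda\}$, $\lambda\in\mathbb C^*$, act as zero. Hence $T$ acts trivially.

The group $Sp(\Lambda)$ is generated by the conjugates of one elementary transvection. So it is enough to consider the automorphism $\phi_0$ which sends $Y_1$ to $-X_1Y_1$ and fixes the other generators.

Let $V'=\{v\in V: v(e)=1\}$. Its preimage in $H_n$ is the centraliser of $\rho_0(X_1)$, which is $H_{n-1}\times\mathbb Z/p$. By (2.2, lemma), the stack
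$$[\mathbb P(W)/V']=[(W\setminus0)/(H_{n-1}\times\mathbb Z/p)]$$
is acyclic. For $s=\pm1$, consider the smooth divisors
$$D=\{a=1\}\subset Z,\qquad D_s=\{(z,\lambda):\lambda^pa(z)^s=1\}\subset Z\times\mathbb A^1 .$$
Since $V/V'$ permutes the $p$-th roots of $a$ simply transitively, we have
$$D\cong(\ker e\times\mathbb P(W))/V',\qquad D_s\cong(T\times\mathbb P(W))/V',$$
where $\ker e$ is the subtorus of $T$ on which $t(e)=1$. These are torsors under tori over $[\mathbb P(W)/V']$, so they are acyclic.

Put $Z^\circ=Z\setminus D$ and $O_s=(Z\times\mathbb A^1)\setminus D_s$. By the Gysin sequence, the restriction $j^*:A^*(Z)\to A^*(Z^\circ)$ and the pull-back $\mathrm{pr}^*:A^*(Z)\to A^*(O_s)$ are isomorphisms. The inverse of $\mathrm{pr}^*$ is restriction to $\lambda=0$.

Over $O_s$ the operator $1-\lambda\rho(X_1)^s$ is invertible, and it commutes with the images of all the generators other than $Y_1$. So we obtain another representation of $\mathcal A$ by the substitution
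$$\rho(Y_1)\longmapsto\big(1-\lambda\rho(X_1)^s\big)\,\rho(Y_1),$$
leaving the other generators alone. This commutes with conjugation, and defines a morphism $h_s:O_s\to Z$.

At $\lambda=0$ the map $h_s$ is the identity, and therefore $h_s^*=\mathrm{pr}^*$. Setting $\lambda=1$, we get morphisms $k_s:Z^\circ\to Z$ with $k_s^*=j^*$. The identity
$$1-X_1=(-X_1)(1-X_1^{-1})$$
says that $k_1=\phi_0\circ k_{-1}$. Hence $j^*=j^*\phi_0^*$, and $\phi_0^*$ is the identity. ∎

**3.5.** *Main result.* We can now complete the induction.

**Theorem.** *The stack $BH_n$ is acyclic for every $n\ge 0$.*

*Proof.* We prove that $BH_n$ and $F_n$ are both acyclic. This is clear for $n=0$, so assume it for all smaller values, and put $d=p^n$. By (3.2, lemma) and (2.2, lemma), for every null $M$ we have
$$A^*(\mathcal Y_n;M)=A^*(F_n;M).$$
This vanishes in degrees $\geq d$. It remains to prove that it vanishes in degrees less than $d$.

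Suppose first that $pM=0$. The field $\mathbb F_{p^{2n}}$ carries the symplectic form $\mathrm{Tr}(c\,xy^{p^n})$, where $c\neq0$ and $c^{p^n}=-c$. This form is preserved by multiplication by an element of order $p^n+1$. The map $Sp_{2n}(\mathbb Z)\to Sp_{2n}(\mathbb F_p)$ is onto. So some $\gamma\in Sp(\Lambda)$ has an eigenvalue of order $d+1$ modulo $p$. Choose $\phi$ and $w$ as in $(**)$.

Take a representation of the normaliser of $V$, with an invariant open subset $U$ on which $V$ acts freely and whose complement has codimension greater than $d+1$. Then
$$Z'=(T\times\mathbb P(W)\times U)/V\longrightarrow Y=(\mathbb P(W)\times U)/V$$
is a $T$-torsor of varieties. We lift $\phi$ to $Z'$ by letting it act on $U$ as $w^{-1}$.

In degrees at most $d$, we have $A^*(Y;M)=A^*(\mathcal Y_n;M)$ and $A^*(Z';M)=A^*(Z;M)$, the latter compatibly with $\phi$. By (3.4, proposition), all the hypotheses of (2.3, proposition) hold. Hence $A^*(\mathcal Y_n;M)=0$.

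Now let $M$ be any null cycle module. The kernel and cokernel of multiplication by $p$ are null and killed by $p$. So $p$ acts bijectively on $A^*(\mathcal Y_n;M)$. This group is also killed by $p^{2n}$, by the transfer for the covering $\mathbb P(W)\to\mathcal Y_n$. It is therefore zero. ∎

**3.6.** *Finite groups.*

**Corollary.** *If the Sylow $p$-subgroups of $G$ have a commutator subgroup of order at most $p$, then $BG$ is acyclic.*

*Proof.* By (2.2, lemma) we may assume that $G$ is a $p$-group, and that it is not abelian. Let $C$ be its centre. Then $[G,G]\subset C$, the quotient $G/C$ is elementary abelian, and the commutator is a symplectic form on it.

Embed $C$ in a torus $S=\mathbb G_m\times S'$ so that $[G,G]$ lies in the first factor. A central extension of an abelian group by the divisible group $S$ is determined by its commutator form. So the group $GS=(G\times S)/C$ is isomorphic to $H_n\times S'$ for some $n$. Finally, $BG$ is a torsor over $B(GS)$ under the torus $S/C$. ∎

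## 4. The Chow ring and cobordism

**4.1.** Throughout this section $G$ is a finite group such that $BG$ is acyclic. Let $W$ be a faithful representation of dimension $d$. For $r\ge d$, let $U_r$ be the variety of injective linear maps $W\to\mathbb C^r$, and put $X_r=U_r/G$. These varieties approximate $BG$.

They are acyclic. Indeed, $X_d$ is obtained from $BG$ by choosing the vectors of a basis of $W^*$ one at a time, and each step is the complement of a subbundle in a vector bundle. For general $r$, the Schubert cells of the Grassmannian stratify $X_r$ by products of $X_d$ with affine spaces.

The variety $X_{r+1}$ contains a vector bundle over $X_r$ as an open subset. So the restriction $\Omega^*(X_{r+1})\to\Omega^*(X_r)$ is onto.

**4.2.** *Künneth formulae.* In this paragraph everything is localised at $p$. We use three facts about the motivic spectrum $MGL$.

- For smooth $Y$ one has $MGL^{2i,i}(Y)=\Omega^i(Y)$, and $MGL^{j,i}(Y)=0$ for $j>2i$ [Le].
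- If $\mathcal E$ is an $MGL$-module, the $\mathcal E$-cohomology groups of fields form cycle modules $M$. The coniveau spectral sequence converging to $\mathcal E^{**}(Y)$ has the groups $A^*(Y;M)$ as its $E_2$-term [D].
- The suspension spectrum of a smooth complex variety is dualisable [Ri].

**Proposition.** *Let $X$ be an acyclic smooth variety. Then its motive is mixed Tate, the $L$-module $\Omega^*(X)$ is finitely presented, and*
$$\Omega^*(X)\otimes_L\Omega^*(Y)\cong\Omega^*(X\times Y)$$
*for every smooth variety $Y$.*

*Proof.* Let $\mathcal E$ be the cofibre of the cellular approximation to the module $MGL\wedge X_+$. Its bigraded homotopy groups vanish, so its cycle modules are null. Hence $\mathcal E^{**}(X)=0$. The map $MGL\wedge X_+\to\mathcal E$ is therefore zero, and $MGL\wedge X_+$ is cellular. The same argument applies with motivic cohomology in place of $MGL$, and shows that the motive of $X$ is mixed Tate.

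It follows that the dual module $\mathcal D=F(X_+,MGL)$ is compact and cellular. Say that the cell $\Sigma^{2i+a,i}MGL$ has level $a$. The groups $\pi_{2i+a,i}$ of $\mathcal D$ and of $MGL$ vanish for $a<0$. So the usual procedure builds $\mathcal D$ by attaching cells of levels $0,1,2,\dots$ in turn.

Let $C_1\to C_0$ be the map of free $L$-modules given by the attaching maps of the cells of level $1$. Since $MGL^{j,i}(Y)=0$ for $j>2i$, we find
$$\Omega^*(X\times Y)=\mathcal D^{2*,*}(Y)=\mathrm{coker}\big(C_1\otimes_L\Omega^*(Y)\to C_0\otimes_L\Omega^*(Y)\big).$$
Comparing with the case where $Y$ is a point gives the Künneth formula. Finally $\mathcal D$ is a retract of a finite subcomplex, so $\Omega^*(X)$ is a retract of a finitely presented module. ∎

**4.3.** *Morava theories.* Put $R=\mathbb Z_p[v_1,v_2,\dots]$, the coefficient ring of $BP$ with $p$-adic scalars, and
$$\Omega_r=\Omega^*(X_r)\otimes_LR,\qquad\Theta_r=MU^*(X_r)\otimes_LR .$$
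These are finitely presented graded $R$-modules, and so they are compact in each degree. Let $\Omega$ and $\Theta$ be their inverse limits, taken degree by degree. Thus $\Theta$ is the $p$-adic $BP$-cohomology of $BG$, and there is a ring homomorphism $\Omega\to\Theta$.

Let $E$ be Morava E-theory of height $m$, with maximal ideal $\mathfrak m$, and let $K=E/\mathfrak m$. We have $E^*(X_r)=\Theta_r\otimes_RE^*$, and the $E$- and $K$-cohomology of $BG$ are the inverse limits of those of the $X_r$. We shall use the following results.

- $K^*(BG)$ is finite-dimensional over $K^*$ [Ra].
- The transfer of $1$ along the diagonal, $\Delta\in K^*(BG)\otimes_{K^*}K^*(BG)$, is a non-degenerate tensor [S].
- If $K^*(BG)$ is even, then $E^*(BG)$ is free of finite rank and reduces to $K^*(BG)$ modulo $\mathfrak m$ [HS, §8].

**Lemma (1).** *$K^*(BG)$ and $E^*(BG)$ are spanned by the image of $\Omega$. In particular they are even, and $E^*(BG)$ is free.*

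*Proof.* Let $\Delta_{s,r}\in\Omega_s\otimes_R\Omega_r$ be the push-forward of $1$ along the covering
$$(U_s\times U_r)/G\longrightarrow X_s\times X_r .$$
Here we use (4.2, proposition). The class $\Delta_{r,r}$ maps to the restriction of $\Delta$.

For $r$ large, $K^*(BG)$ injects into $K^*(X_r)$, and $\Omega\to\Omega_r$ is onto. So $\Delta$ lies in $S\otimes S$, where $S\subset K^*(BG)$ is the span of the image of $\Omega$. As $\Delta$ is non-degenerate, $S=K^*(BG)$. The statement for $E$ follows by Nakayama's lemma. ∎

**Lemma (2).** *A non-zero homogeneous element $z$ of a finitely presented graded $R$-module $Q$ remains non-zero in $Q\otimes_RE^*$ when $m$ is large.*

*Proof.* Choose $j$ so that $Q$ is extended from a graded module $Q_0$ over $R_0=\mathbb Z_p[v_1,\dots,v_j]$, with $z\in Q_0$. The annihilator of $z$ is a proper homogeneous ideal, so $z$ survives localisation at $(p,v_1,\dots,v_j)$.

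Let $m>j$, and set the periodicity generator of $E^*$ equal to $1$. We obtain a power series ring over the Witt vectors, with $v_1,\dots,v_j$ among its variables. It is faithfully flat over this localisation of $R_0$. ∎

**4.4.** *The cycle map.*

**Proposition.** *The map $\Omega\to\Theta$ is an isomorphism.*

*Proof.* Let $z\in\Theta$. By (4.3, lemma (1)), its component $z_r$ maps to zero in $\mathrm{coker}(\Omega_r\to\Theta_r)\otimes_RE^*$ for every $m$. By (4.3, lemma (2)), $z_r$ comes from $\Omega_r$. Compactness now shows that $z$ comes from $\Omega$.

Suppose next that $z\in\Omega$ maps to zero. Fix $r$, $m$ and an integer $k$. We shall show that $z_r$ vanishes in $\Omega_r\otimes_RE^*/\mathfrak m^k$. By Krull's intersection theorem and (4.3, lemma (2)), this will imply that $z_r=0$.

Let $\tau\in\Omega$ be the transfer of $1$ from the trivial subgroup. Its image in $K^*(BG)$ is the contraction of $\Delta$ with the augmentation, so it is not zero. Since $E^*(BG)$ is free, there is an $E^*$-linear form $\theta$ on it with $\theta(\tau)=1$.

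The kernels of the maps $E^*(BG)\to E^*(X_s)$ have zero intersection. By Chevalley's lemma, they lie in $\mathfrak m^kE^*(BG)$ for $s$ large. For such $s$, the form $\theta$ induces an $R$-linear map
$$\theta_s:\Omega_s\longrightarrow E^*/\mathfrak m^k .$$
It sends $\tau_s$ to $1$, and it vanishes on the ideal generated by $z_s$.

The classes $z_s$ and $z_r$ have the same pull-back to $(U_s\times U_r)/G$. Indeed, by homotopy invariance both are the restriction of $z_{s+r}$. The projection formula then gives
$$(z_s\otimes1)\,\Delta_{s,r}=(1\otimes z_r)\,\Delta_{s,r}.$$
Apply $\theta_s\otimes1$. We obtain $z_r\,u=0$ in $\Omega_r\otimes_RE^*/\mathfrak m^k$, where $u=(\theta_s\otimes1)\Delta_{s,r}$.

The restriction of $u$ to a point of $X_r$ is $\theta_s(\tau_s)=1$. The kernel of this restriction is generated by classes supported in positive codimension, so it is nilpotent [LM]. Hence $u$ is invertible, and the claim follows. ∎

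**4.5.** *Conclusion.* Together with (3.6, corollary), the following proves the theorem stated in 1.2.

**Theorem.** *All the conclusions of (1.2, theorem) hold for any finite group $G$ such that $BG$ is acyclic.*

*Proof.* Recall that $\Omega^*\otimes_L\mathbb Z=CH^*$ [LM]. So (1) follows from 4.1 and (4.2, proposition). Part (2) follows from (4.3, lemma (1)) and (4.4, proposition).

The isomorphism $\Omega\to\Theta$ is a homeomorphism of compact groups in each degree. Divide both sides by the closure of the ideal $(v_1,v_2,\dots)$. On the left we obtain $CH^*(BG)\otimes\mathbb Z_p$. On the right we obtain the $p$-completion of $MU^*(BG)\hat\otimes_{MU^*}\mathbb Z$, using the Mittag-Leffler property of $MU^*(BG)$ [T2, §2]. The induced map is $cl^0$. In positive degrees its source and target are killed by $|G|$, so completing at $p$ is the same as localising. This gives (3).

Finally let $G$ be a $p$-group, and let $X$ be the quotient of the open subset of $W$ where $G$ acts freely. Over any field, the Chow ring of $X$ is a quotient of that of $BG$. By (1), the map $CH^*(X)\to CH^*(X_F)$ is then onto for every finitely generated field $F/\mathbb C$; there is nothing to check away from $p$. By [T4, Theorem 2.1 and Corollary 2.2], this implies that a smooth compactification of $X$ has universally trivial $CH_0$, and trivial unramified cohomology with coefficients in every cycle module. ∎

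## 5. A word on Chevalley groups

**5.1.** *Central products.* The Heisenberg groups control other central products as well. If $X$ and $J$ each contain a given central $\mathbb G_m$, we write $X\circ J$ for the quotient of $X\times J$ which identifies the two copies. Thus $H_n\circ H_1=H_{n+1}$.

Let $N=\mathbb G_m\wr\mathbb Z/p\subset GL_p$. Every finite irreducible $p$-subgroup $P$ of $GL_p(\mathbb C)$ is conjugate into $N$. Put $J=P\cdot\mathbb G_m$; the group $H_1$ is an example.

**Lemma.** *Suppose that $BX$ is acyclic. Then $B(X\circ J)$ is acyclic if and only if $B(X\circ N)$ is.*

*Proof.* Write $N/\mathbb G_m=S\rtimes\langle\sigma\rangle$, with $S=\mathbb G_m^p/\mathbb G_m$. Since $\mathbb Z_p[\zeta]$ is a discrete valuation ring, the finite $\sigma$-invariant $p$-subgroups of $S$ are the kernels $S_j$ of $(1-\sigma)^j$. The map $1-\sigma$ is onto. So after conjugation $J/\mathbb G_m=S_j\rtimes\langle\sigma\rangle$ with $j\geq1$.

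The endomorphism $(1-\sigma)^j$ of $\mathbb G_m^p$ kills the scalars. It thus defines a $p$-dimensional representation of $N/\mathbb G_m$, in which $\sigma$ permutes the coordinates. There are finitely many orbits on the associated projective space. The open one has stabiliser $J/\mathbb G_m$, and the others have stabilisers contained in $S$.

So a projective bundle over $B(X\circ N)$ is stratified by $B(X\circ J)$ and by stacks $BX\times BD$ with $D$ diagonalisable. We conclude by (2.2, lemma). ∎

**5.2.** This lemma allows us to exchange the factors of $H_n=H_1\circ\dots\circ H_1$ one at a time.

**Theorem.** *Let $P_1,\dots,P_k$ be finite irreducible $p$-subgroups of $GL_p(\mathbb C)$, and let $P\subset GL_{p^k}(\mathbb C)$ be their tensor product. The conclusions of (1.2, theorem) hold for every finite group with Sylow $p$-subgroup $P$.*

*Proof.* Put $J_i=P_i\cdot\mathbb G_m$. We show by induction on $k$ that $B(H_n\circ J_1\circ\dots\circ J_k)$ is acyclic for all $n$. The case $k=0$ is (3.5, theorem).

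Let $X=H_n\circ J_1\circ\dots\circ J_{k-1}$. By induction, $BX$ and $B(X\circ H_1)$ are acyclic. Applying (5.1, lemma) twice, so are $B(X\circ N)$ and $B(X\circ J_k)$.

Now $BP$ is a $\mathbb G_m$-torsor over $B(J_1\circ\dots\circ J_k)$, so it is acyclic. The result follows from (2.2, lemma) and (4.5, theorem). ∎

**5.3.** *Example.* Let $\mathbf G$ be the image of $(GL_p)^k$ in $GL_{p^k}$, a split reductive group. Let $q\equiv1\pmod p$, with $q\equiv1\pmod 4$ if $p=2$, and let $p^a$ be the largest power of $p$ dividing $q-1$.

A Sylow $p$-subgroup of $\mathbf G(\mathbb F_q)$ is the tensor product of $k$ copies of $\mathbb Z/p^a\wr\mathbb Z/p$. So at $p$, the cobordism of $B\mathbf G(\mathbb F_q)$ is even and $cl^0$ is an isomorphism. For $k\geq2$ the group $\pi_1(\mathbf G_{\mathbb C})$ has $p$-torsion, and these Chevalley groups lie outside the range considered in [G1].

## References

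[D] F. Déglise, *Orientable homotopy modules*, Amer. J. Math. 135 (2013).

[EKLV] H. Esnault, B. Kahn, M. Levine and E. Viehweg, *The Arason invariant and mod 2 algebraic cycles*, J. Amer. Math. Soc. 11 (1998).

[FG] V. Fock and A. Goncharov, *Cluster ensembles, quantization and the dilogarithm*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[G1] P. Guillot, *Chow rings and cobordism of some Chevalley groups*, Math. Proc. Cambridge Philos. Soc. 136 (2004).

[G2] P. Guillot, *Geometric methods for cohomological invariants*, Doc. Math. 12 (2007).

[G3] P. Guillot, *The Chow rings of $G_2$ and Spin(7)*, J. reine angew. Math. 604 (2007); addendum, ibid. 619 (2008).

[HS] M. Hovey and N. Strickland, *Morava K-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999).

[K] I. Kriz, *Morava K-theory of classifying spaces: some calculations*, Topology 36 (1997).

[Le] M. Levine, *Comparison of cobordism theories*, J. Algebra 322 (2009).

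[LM] M. Levine and F. Morel, *Algebraic cobordism*, Springer, 2007.

[P] T. Pădurariu, *Groups of order $p^3$ are mixed Tate*, Rend. Semin. Mat. Univ. Padova 140 (2018).

[Ra] D. Ravenel, *Morava K-theories and finite groups*, Contemp. Math. 12 (1982).

[RWY] D. Ravenel, W. S. Wilson and N. Yagita, *Brown–Peterson cohomology from Morava K-theory*, K-Theory 15 (1998).

[Ri] J. Riou, *Dualité de Spanier–Whitehead en géométrie algébrique*, C. R. Math. Acad. Sci. Paris 340 (2005).

[Ro] M. Rost, *Chow groups with coefficients*, Doc. Math. 1 (1996).

[S] N. Strickland, *K(n)-local duality for finite groups and groupoids*, Topology 39 (2000).

[SY] B. Schuster and N. Yagita, *Morava K-theory of extraspecial 2-groups*, Proc. Amer. Math. Soc. 132 (2004).

[T1] B. Totaro, *Torsion algebraic cycles and complex cobordism*, J. Amer. Math. Soc. 10 (1997).

[T2] B. Totaro, *The Chow ring of a classifying space*, Proc. Sympos. Pure Math. 67 (1999).

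[T3] B. Totaro, *Group cohomology and algebraic cycles*, Cambridge University Press, 2014.

[T4] B. Totaro, *The motive of a classifying space*, Geom. Topol. 20 (2016).

[TY] M. Tezuka and N. Yagita, *Cohomology of finite groups and Brown–Peterson cohomology*, Lecture Notes in Math. 1370 (1989).
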